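\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\cR{\mathcal{R}}
\def\cO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\hO{\widehat{\mathcal{O}}}
\def\m{\mathfrak{m}}
\def\p{\partial}
\def\a{\alpha}
\def\be{\beta}
\def\g{\gamma}
\def\de{\delta}
\def\ep{\varepsilon}
\def\la{\lambda}
\def\om{\omega}
\def\si{\sigma}
\def\ze{\zeta}
\def\De{\Delta}
\def\mb{\mathbf}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}

\subjclass[2020]{74B20, 53B25, 35N10, 32S65}

\begin{document}
\title[Constant stretches and Ericksen's problem]{Deformations with constant stretches and the solution of Ericksen's problem}
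\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ericksen's problem (1954) asks for all deformations that are in equilibrium in every homogeneous, isotropic, incompressible elastic material. The case of three distinct constant principal stretches has remained open. In this case the graph of the deformation has constant Jordan angles. By studying the structure equations of the principal frame we prove that the deformation is affine or belongs to the family of Singh--Pipkin and Klingbeil--Shield. Hence the known list of universal deformations is complete.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Many of the classical exact solutions of finite elasticity, such as the bending of a block, the torsion of a cylinder and the inflation of a spherical shell, solve the equilibrium equations for all isotropic incompressible materials at once. Ericksen \cite{e1} asked for a complete list of such deformations. Besides the affine maps, five families are known. By 1972 it had been shown that any further example must have three distinct constant principal stretches, and the existence of such an example has been undecided since then. We show that there is none. Our motivation is that a map has constant stretches exactly when its graph has constant Jordan angles in the sense of Jost--Xin--Yang \cite{jxy}. In the principal frame, derivatives of the connection coefficients are governed by quadratic equations. We do not try to solve these equations by elimination. We show instead that every non-affine solution degenerates, over the complex numbers, to a self-similar one, and we then prove that the self-similar solutions are rigid.

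We first recall the problem and what is known about it.

\subsection{Universal deformations}

A \textit{deformation} is a $C^\infty$ map $\chi$ from a connected open subset of $\R^3$ into $\R^3$ whose gradient $\mb F$ satisfies $\det\mb F=1$. All questions below are local, so we may assume that $\chi$ is injective and regard $\mb B=\mb F\mb F^T$ as a tensor field on the image. Its eigenvalues are $\ell_1^2,\ell_2^2,\ell_3^2$, where the $\ell_i>0$ are the \textit{principal stretches}. A homogeneous, isotropic, incompressible hyperelastic material is given by a stored energy $W(I_1,I_2)$, with $I_1=\tr\mb B$ and $I_2=\tr\mb B^{-1}$. In the absence of body forces the equilibrium equation is
\begin{equation}\label{equil}
\dv\Big(2\frac{\p W}{\p I_1}\mb B-2\frac{\p W}{\p I_2}\mb B^{-1}\Big)=\nabla p .
\end{equation}

\begin{defi}
A deformation is \textbf{universal} if, for every $W$, equation \eqref{equil} holds locally for some pressure $p$.
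\end{defi}

The known examples are listed below, up to rigid motions. Capital letters $(X,Y,Z)$, $(R,\Theta,Z)$, $(R,\Theta,\Phi)$ denote Cartesian, cylindrical and spherical coordinates before the deformation, small letters denote those after it, and $A,\dots,F$ are constants.
\begin{itemize}
\item Family 0: affine maps.
\item Family 1: $r^2=2AX$, $\theta=BY$, $z=Z/(AB)+CY$.
\item Family 2: $x=AR^2/2$, $y=\Theta/(AB)$, $z=BZ+C\Theta$.
\item Family 3: $r^2=AR^2+B$, $\theta=C\Theta+DZ$, $z=E\Theta+FZ$, with $A(CF-DE)=1$.
\item Family 4: $r^3=\pm R^3+A$, $\theta=\pm\Theta$, $\phi=\Phi$.
\item Family 5: $r=AR$, $\theta=B\log R+C\Theta$, $z=DZ$, with $A^2CD=1$.
\end{itemize}

\subsection{Ericksen's problem}

For compressible materials only affine maps are universal \cite{e2}. In the incompressible case Ericksen \cite{e1} obtained Families 0--4 and left two possibilities undecided: two of the stretches coincide, or all of them are constant. After Fosdick \cite{f} had noticed a special case, Singh--Pipkin \cite{sp} and Klingbeil--Shield \cite{ks} found Family 5, whose stretches are constant. The case of coinciding stretches was settled by Marris--Shiau \cite{ms} and Kafadar \cite{k}; see also \cite{mo}. These results can be summarized as follows.

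\begin{pro}[\cite{e1,ms,k}]\label{known}
Let $\chi$ be a universal deformation. Every point of a dense open subset of its domain has a neighborhood on which either $\chi$ belongs to one of the Families 0--5, or the principal stretches are three distinct constants.
\end{pro}

For three distinct constant stretches, the earlier results need extra hypotheses. Fosdick--Schuler \cite{fs} treated plane deformations with uniform transverse stretch. The work closest to ours is that of Kafadar \cite{k} and Marris \cite{m1,m2}. They wrote the equations in the frame of principal directions $n_i$, and Marris excluded new solutions under additional conditions on the abnormalities $n_i\cdot\operatorname{curl}n_i$. More recently, Goodbrake--Yavari--Goriely \cite{gyg} showed that all the known solutions are symmetric under Lie subgroups of the Euclidean group. We refer to \cite{gyg,lb} for recent accounts of the open case.

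\subsection{Constant stretches and constant Jordan angles}

The Jordan angles between a tangent space of $\operatorname{graph}\chi\subset\R^3\times\R^3$ and the first factor are $\arctan\ell_i$. So the open case concerns graphs with constant Jordan angles.

Such submanifolds were introduced in \cite{jxy} in order to characterize the Lawson--Osserman cone. The method there is to differentiate the constant angles, which ties the connection between the angle spaces to the second fundamental form. The compatibility equations then express derivatives of the second fundamental form quadratically in the form itself, and these expressions are confronted with the field equation. Our computation in the principal frame resembles this scheme, with \eqref{equil} in place of minimality. In \cite{jxy} the last step produces sums of squares. Here it produces an overdetermined polynomial system, and most of the paper is devoted to that system.

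\subsection{Main results}

In Section \ref{s2} we derive the structure equations. They imply that the connection coefficients and all their derivatives generate a finitely generated graded ring. The principal frame acts by three vector fields on the associated complex cone.

In Section \ref{s3} we use Bott's vanishing argument for holomorphic foliations \cite{bott} to find a ray of the cone that is invariant under all three fields. This plays the part that Borel's fixed point theorem plays for solvable groups. Invariant rays turn out to be of two types. One corresponds to Family 5. The other is a complex solution on the Heisenberg group, and we show that it cannot arise from a real deformation.

In Section \ref{s4} we prove that a cone containing a ray of the first type comes from Family 5. This gives our main theorem.

\begin{thm}\label{main}
Let $\chi$ be a universal deformation whose principal stretches are constant and pairwise distinct. Then $\chi$ is real analytic, and either it is affine or it belongs to Family 5 near every point.
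\end{thm}

No symmetry and no condition on the principal directions is assumed. Together with Proposition \ref{known}, which is not used elsewhere in the paper, the theorem answers Ericksen's question.

\begin{thm}\label{main2}
The Families 0--5 are the only universal deformations. More precisely, a universal deformation belongs to one of these families near every point of a dense open subset of its domain.
\end{thm}

\section{On the principal frame of a universal deformation}\label{s2}

From now on $\chi$ is as in Theorem \ref{main}, and we work on a ball $\Omega$ in its image. Indices are taken modulo $3$. \textit{Definitions and general identities written with the indices $1,2,3$ are understood together with their cyclic permutations.}

\subsection{Connections}

Let $n_1,n_2,n_3$ be orthonormal eigenvector fields of $\mb B$. The tensors $\mb I,\mb B,\mb B^{-1}$ and the tensors $n_i\otimes n_i$ have the same span over $\R$. Since $I_1$ and $I_2$ are constant, \eqref{equil} yields real functions $\phi_i$ with
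$$\nabla\phi_i=\dv(n_i\otimes n_i)=(\dv n_i)n_i+\nabla_{n_i}n_i,\qquad \phi_1+\phi_2+\phi_3=0.$$
In particular $n_j\phi_i=-\langle[n_i,n_j],n_i\rangle$ for $i\ne j$.

It is convenient to rescale the frame by complex constants. Put
$$\a_1=\ell_2^{-2}-\ell_3^{-2},\qquad \be_i=\ell_i^{-2}\a_i,\qquad \g_i=\a_i\be_i,\qquad e_i=\sqrt{\a_i}\,n_i,$$
and let $\om^i$ be the coframe dual to $e_i$. The constants $\a_i,\be_i,\g_i$ are real and nonzero. The vectors $\a$ and $\be$ are linearly independent, and $\sum\a_i=\sum\be_i=0$. It follows that
\begin{equation}\label{heron}
(\g_3-\g_1-\g_2)^2-4\g_1\g_2=(\a_1\be_2-\a_2\be_1)^2\neq0 .
\end{equation}
The Euclidean metric of $\Omega$ and the pull-back of the Euclidean metric by $\chi^{-1}$ are
$$g_\a=\sum\a_i(\om^i)^2,\qquad g_\be=\sum\be_i(\om^i)^2 .$$
Both are flat. Define $x_1=e_1\phi_2$, $y_1=e_1\phi_3$ and $s_1=x_1+y_1$. Then
\begin{equation}\label{br}
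d\phi_1=-s_1\om^1+y_2\om^2+x_3\om^3,\qquad [e_1,e_2]=-y_2e_1+x_1e_2+z_3e_3,
\end{equation}
where the second formula defines $z_3$. We also put
\begin{equation}\label{defs}
w_1=z_2+z_3,\qquad \g_1\mu_1=x_1y_1+\tfrac14w_1^2,\qquad N_3=x_1x_2+y_1y_2-x_2y_1 .
\end{equation}

Let $a_i=\sqrt{\a_i}$. The forms $\vartheta^i=a_i\om^i$ are orthonormal for $g_\a$. By Koszul's formula, the connection form $\si_3=g_\a(\nabla(e_1/a_1),e_2/a_2)$ equals $\tau_3/(a_1a_2)$, where
\begin{equation}\label{tau}
\tau_3=\a_1y_2\,\om^1-\a_2x_1\,\om^2+t_3\,\om^3,\qquad
2t_3=\a_1z_1+\a_2z_2-\a_3z_3=\a_1w_2+\a_2w_1 .
\end{equation}
Regard $\vartheta$ and $\si$ as $\C^3$-valued forms. The structure equations of the flat metric $g_\a$ are
\begin{equation}\label{cartan}
d\vartheta(U,V)=\si(V)\times\vartheta(U)-\si(U)\times\vartheta(V),\qquad d\si(U,V)=-\si(U)\times\si(V).
\end{equation}
The second one is equivalent to
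\begin{equation}\label{flat}
\a_3\,d\tau_3+\tau_1\wedge\tau_2=0 .
\end{equation}
Formulas \eqref{tau}--\eqref{flat} also hold with $\be$ in place of $\a$.

\subsection{Derivatives of the connection coefficients}

\begin{lem}\label{system}
There are functions $u_1,u_2,u_3$ such that
\begin{gather}
e_1z_1=2s_1z_1,\qquad e_1z_2=2(x_1z_2-u_1),\qquad e_1z_3=2(y_1z_3+u_1),\label{S1}\\
e_1x_2=u_3-z_3y_3+y_1(x_2-y_2),\qquad e_2y_1=u_3+z_3x_3-x_2(x_1-y_1),\label{S2}\\
e_1y_2+e_2x_1=2x_1y_2+N_3-u_3,\label{S3}\\
\begin{aligned}
e_1x_1&=x_1^2-\g_1\mu_3-\tfrac14w_1(3z_3-z_2),\\
e_1y_1&=y_1^2-\g_1\mu_2-\tfrac14w_1(3z_2-z_3).
\end{aligned}\label{S4}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{br}, $d\om^1=\om^1\wedge d\phi_1-z_1\om^2\wedge\om^3$. Applying $d$ gives $e_1z_1=2s_1z_1$. Evaluating \eqref{flat} on $(e_2,e_3)$ gives
$$e_2t_3+\a_2\big(e_3x_1-y_3(x_1-y_1)\big)-\a_1y_2z_1+x_2(t_2-t_3)=0 .$$
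Since $e_2z_2=2s_2z_2$, this can be written as
$$\a_1\big(\tfrac12e_2z_1-y_2z_1\big)+\a_2\big(e_3x_1+z_2y_2-y_3(x_1-y_1)\big)+\a_3\big(x_2z_3-\tfrac12e_2z_3\big)=0 .$$
The same holds for $\be$, so the three expressions in parentheses are equal. Call their common value $u_2$. This proves \eqref{S1} and the first equation in \eqref{S2}. The bracket relation \eqref{br}, applied to $\phi_3$ and to $\phi_1$, reads
$$e_1x_2-e_2y_1=x_1x_2-y_1y_2-z_3s_3,\qquad e_1y_2+e_2s_1=y_2s_1+x_1y_2+z_3x_3 .$$
The second equation in \eqref{S2} and \eqref{S3} follow.

Evaluating \eqref{flat} on $(e_1,e_2)$ gives
$$\a_2(e_1x_1-x_1^2)+\a_1(e_2y_2-y_2^2)+z_3t_3=(t_1t_2+\a_1\a_2x_3y_3)/\a_3 .$$
Here $4t_1t_2=\a_1\a_2w_3^2+\a_3\big(\a_2w_1(z_2-z_3)+\a_1w_2(z_1-z_3)\big)$. Hence
$$\frac{e_1x_1-x_1^2+\frac14w_1(3z_3-z_2)}{\a_1}+\frac{e_2y_2-y_2^2+\frac14w_2(3z_3-z_1)}{\a_2}+\frac{-\g_3\mu_3}{\a_3}=0,$$
and likewise for $\be$. The vectors $(1/\a_i)$ and $(1/\be_i)$ are independent and both annihilate $(\g_i)$. So the three numerators are $-\g_1\mu_3$, $-\g_2\mu_3$, $-\g_3\mu_3$, which is \eqref{S4}.
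\end{proof}

\noindent\textbf{Remarks:}
\begin{itemize}
\item Up to constant factors, $x_k,y_k,w_k$ are the nine components of the second fundamental form of $\operatorname{graph}\chi$ that are not annihilated by \cite[Lemma 2.1]{jxy}, and Lemma \ref{system} is the counterpart of \cite[\S2.3]{jxy}. The conditions that it encodes are those studied in \cite{k,m1,m2}.
\item We are free to permute the $e_k$ and to change their signs. Changing the sign of $e_k$ changes the signs of $x_k,y_k,z_1,z_2,z_3$. Exchanging $e_1$ and $e_2$ has the effect $x_1\leftrightarrow y_2$, $y_1\leftrightarrow x_2$, $x_3\leftrightarrow y_3$, $z_1\leftrightarrow-z_2$, $z_3\mapsto-z_3$.
\end{itemize}

Put $V_3=e_1y_2-x_1y_2$ and $W_3=e_2x_1-x_1y_2$. Then \eqref{S3} says that $V_3+W_3=N_3-u_3$.

\begin{lem}
We have
\begin{equation}\label{C1}
z_1V_3-z_2W_3=x_1u_2+y_2u_1+z_3(w_2x_3+w_1y_3).
\end{equation}
Moreover, with $P=e_1x_1-x_1^2$ and $Q=e_2y_2-y_2^2$,
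\begin{equation}\label{C2}
\begin{aligned}
e_1W_3&=(e_2-2y_2)P+x_1(3W_3-V_3)+z_3\,e_3x_1,\\
e_2V_3&=(e_1-2x_1)Q+y_2(3V_3-W_3)-z_3\,e_3y_2 .
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
By \eqref{S1}, $e_1(z_1+z_2+z_3)=2(x_1w_3+y_1w_2)$. Apply the bracket relation \eqref{br} to $z_1+z_2+z_3$ and substitute \eqref{S1} and \eqref{S2}. The result is
$$(z_2-z_1)(u_3-N_3)+w_3(V_3-W_3)=2(x_1u_2+y_2u_1)+2z_3(w_2x_3+w_1y_3).$$
As $u_3-N_3=-V_3-W_3$, this is \eqref{C1}. Equations \eqref{C2} are the bracket relation applied to $x_1$ and to $y_2$.
\end{proof}

\subsection{A vanishing lemma}

The next lemma holds in any integral domain over $\C$ with derivations $e_k$ satisfying the bracket relations and \eqref{S1}--\eqref{S4}.

\begin{lem}\label{planar}
Suppose that $z_1=z_2=z_3=y_1=x_2=0$, $x_3=y_3$ and $x_1\ne0$. Then $x_3=y_3=0$, and both $f=x_1$ and $f=y_2$ satisfy
\begin{equation}\label{fam5}
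e_1f=x_1f,\qquad e_2f=y_2f,\qquad e_3f=0 .
\end{equation}
\end{lem}

\begin{proof}
Write $x=x_1$, $y=y_2$, $\mu=\mu_3=x_3^2/\g_3$ and $V=V_3$. By \eqref{S1} all $u_k$ vanish. By \eqref{S2}, $e_3x=e_3y=0$ and $e_1\mu=e_2\mu=0$. Equations \eqref{S3}, \eqref{S4} and \eqref{C2} become
\begin{align*}
e_1x&=x^2-\g_1\mu,& e_1y&=xy+V,& e_1V&=4xV-2\g_1\mu y,\\
e_2x&=xy-V,& e_2y&=y^2-\g_2\mu,& e_2V&=4yV+2\g_2\mu x .
\end{align*}
Put $S=\g_2x^2+\g_1y^2$ and $\Pi=V^2+\frac12\g_1\g_2\mu^2$. The bracket relation applied to $V$ gives
\begin{equation}\label{VV}
V^2=\mu S+\tfrac12\g_1\g_2\mu^2 .
\end{equation}
Differentiating along $e_1$ and $e_2$, and using \eqref{VV} again, we get
$$x\Pi=\g_1\mu yV,\qquad y\Pi=-\g_2\mu xV .$$
Hence $\mu VS=0$ and $\Pi^2=-\g_1\g_2\mu^2V^2$. Suppose $\mu\ne0$. Then $V\ne0$, since otherwise $\Pi$ would be both zero and nonzero. So $S=0$, and \eqref{VV} gives $\Pi=2V^2=\g_1\g_2\mu^2\neq0$. Thus $\Pi^2=-\frac12\Pi^2$, a contradiction. Therefore $\mu=0$, and $V=0$ by \eqref{VV}.
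\end{proof}

\begin{lem}\label{integrate}
If all $x_k,y_k,z_k$ vanish on $\Omega$, then $\chi$ is affine on $\chi^{-1}(\Omega)$. If $x_1\not\equiv0$, the functions $x_1,y_2$ satisfy \eqref{fam5}, and the other seven vanish, then $\chi$ belongs locally to Family 5 there.
\end{lem}

\begin{proof}
In the first case the frame is parallel for both metrics, so $\chi$ is affine.

In the second case $x_1$ has no zeros and $y_2/x_1$ is constant. For either metric, the orthonormal coframe $\vartheta$ is real, and the real form $dx_1/x_1=x_1\om^1+y_2\om^2$ can be written as $p\vartheta^1+q\vartheta^2$. Here $p,q$ are constant multiples of $x_1$. We have $\si_1=\si_2=0$, so $\vartheta^3$ and $\si_3=q\vartheta^1-p\vartheta^2$ are closed. Put $r=(p^2+q^2)^{-1/2}$, $d\theta=\si_3$ and $dz=\pm\vartheta^3$. Then $dr=-r(p\vartheta^1+q\vartheta^2)$, so the metric is $dr^2+r^2d\theta^2+dz^2$. Moreover $dr$ and $r\,d\theta$ are constant combinations of $\om^1,\om^2$.

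In this way we obtain positively oriented cylindrical coordinates $(r,\theta,z)$ for $g_\a$ and $(R,\Theta,Z)$ for $g_\be$. They satisfy $r=AR$, $d\theta=B\,dR/R+C\,d\Theta$ and $dz=D\,dZ$ with constants $A,B,C,D$. Finally $A^2CD=\det\mb F=1$.
\end{proof}

\subsection{The ring of invariants}\label{ring}

Give weight $j+1$ to the functions $e_{k_1}\cdots e_{k_j}f$, where $f$ is one of the nine functions $x_k,y_k,z_k$. Let $\cR_w$ be the complex span of the products of such functions with total weight $w$, and let $\cR_0=\C$. The formal direct sum $\cR=\bigoplus_w\cR_w$ is a graded ring, and the $e_k$ act on it as derivations of weight one.

\begin{lem}\label{fg}
$\cR$ is a finitely generated integral domain, and $\chi$ is real analytic.
\end{lem}

\begin{proof}
Let $\cR_+$ be the ideal of elements of positive weight. The $e_k$ act on $\cR_+/\cR_+^2$ and commute there. In this quotient we also have $e_je_k\phi_i=e_ke_j\phi_i$ by \eqref{br}, and $e_ke_k\phi_i=0$ by \eqref{S4}. A derivative of $\phi_i$ of order at least four contains a repeated index, so it vanishes in the quotient. By \eqref{S1} and \eqref{S2}, each $e_jz_k$ is a multiple of a second derivative of some $\phi_i$ in the quotient. Hence $\cR$ is generated by finitely many homogeneous elements $P_1,\dots,P_N$ of weight at most three.

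Each $e_kP_j$ is a polynomial in $P_1,\dots,P_N$. The derivatives of the Cartesian components of the frame are given by $\si$. So the $P_j$ and the frame together solve a system $\p_i\mb u=G_i(\mb u)$ in Cartesian coordinates, with polynomial $G_i$. Integrating along the segments issuing from a point shows that $\mb u$ is analytic. Hence $\cR$ is a domain. The metric $g_\be$ is analytic, and so is the isometry $\chi$.
\end{proof}

Assume from now on that $\cR\neq\C$. Let $Y=\Spec\cR\subset\C^N$. It is an irreducible cone for the $\C^*$-action given by the weights, with vertex $0$. Its Euler field $E$ acts on $\cR_w$ as multiplication by $w$. A \textit{ray} is the closure of a $\C^*$-orbit other than the vertex. An ideal is \textit{stable} if the derivations under consideration preserve it. A closed subcone is \textit{invariant} if its ideal is stable under $e_1,e_2,e_3$.

We use three standard facts on derivations of Noetherian $\C$-algebras \cite{s1,s2}. Minimal primes over a stable ideal are stable. The ideal of the singular locus of a variety is stable. A derivation of a domain of finite type extends to its normalization.

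We shall pass to quotients, localizations and completions of $\cR$, where the derivations $e_k$ may become linearly dependent. An expression $\sum K_ie_i$ always denotes an element of the \textit{free} module with basis $e_1,e_2,e_3$. Brackets in this module are defined by \eqref{br} and the Leibniz rule. A $1$-form is an element $\xi$ of the dual module, and $d\xi(U,V)=U\xi(V)-V\xi(U)-\xi([U,V])$. The Jacobi identity, the closedness of the forms $d\phi_i$, and all the equations above are identities in $\cR$, so they persist. In particular, if $K$ acts as the zero derivation and $[e_k,K]=\eta_kK$, then
\begin{equation}\label{contr}
d\xi(e_k,K)=(e_k-\eta_k)\,\xi(K).
\end{equation}

\section{Invariant rays}\label{s3}

\subsection{Existence of an invariant ray}

Let $Y_0$ be minimal among the invariant closed subcones of $Y$ other than $\{0\}$, and let $Y_0^*=Y_0\setminus\{0\}$. By minimality, $Y_0$ is irreducible and $Y_0^*$ is smooth. The systems $(e_1,e_2,e_3)$ and $(e_1,e_2,e_3,E)$ are involutive, so the loci where their ranks drop are invariant. Both ranks are therefore constant on $Y_0^*$. Thus $X=Y_0^*/\C^*$ is a compact connected complex orbifold, and the $e_k$ span a holomorphic subbundle $\mathcal F\subset TX$.

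Choose $d$ divisible by the weights $d_j$ of the $P_j$, and put $\psi_0=\frac1d\log\sum|P_j|^{2d/d_j}$. Then $E\psi_0=1$. The form $i\p\bar\p\psi_0$ descends to $X$, where it is a positive multiple of the pull-back of the Fubini--Study form by a finite map. So it is semipositive, and positive on a dense open set.

The following lemma is Bott's argument \cite{bott}.

\begin{lem}\label{Bott}
Suppose that $Y_0^*$ is covered by open sets, each with a smooth real function $\psi$ and holomorphic functions $\eta_1,\eta_2,\eta_3$, such that

(i) the forms $i\p\bar\p\psi$ define a semipositive form on $X$ that is positive somewhere;

(ii) $e_k\psi-\eta_k=\xi(e_k)$ for a smooth section $\xi$ of $\mathcal F^*$ over $X$.

\noindent Then $\mathcal F=0$.
\end{lem}

\begin{proof}
Suppose $\mathcal F\ne0$ and let $n=\dim X$. Extend $\xi$ to a smooth $(1,0)$-form on $X$. Since $e_k$ and $\eta_k$ are holomorphic, (ii) shows that the $(1,1)$-form $\p\bar\p\psi+\bar\p\xi$ is annihilated by contraction with each $e_k$. Its $n$-th power therefore vanishes. This power differs from $(\p\bar\p\psi)^n$ by $\bar\p$ of an $(n,n-1)$-form. Stokes' theorem gives $\int_X(i\p\bar\p\psi)^n=0$, contrary to (i).
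\end{proof}

\begin{pro}\label{ray}
$Y_0$ is a ray.
\end{pro}

\begin{proof}
Suppose $\dim X\ge1$. Then $\mathcal F\ne0$, since otherwise every ray of $Y_0$ would be invariant. Note that
\begin{equation}\label{neg}
\text{every holomorphic function $f$ of weight $-1$ on $Y_0^*$ vanishes.}
\end{equation}
Indeed, the functions $f^dP_j^{d/d_j}$ are constant on $X$, while the ratios of the $P_j^{d/d_j}$ are not all constant.

If $E$ is not in the span of the $e_k$, Lemma \ref{Bott} applies with $\psi=\psi_0$ and $\eta_k=0$, and we have a contradiction. So locally there is a holomorphic $H=\sum H_ke_k$, with coefficients of weight $-1$, that acts as $-E$. If the $e_k$ have rank three, then $H$ is unique and global, contrary to \eqref{neg}. If they have rank one, then $\mathcal F=0$. So they have rank two.

Let $K=\sum K_ke_k$ be a local nonvanishing holomorphic section, with coefficients of weight $0$, that acts as zero. Then $[e_k,K]=\eta_kK$ with holomorphic $\eta_k$, and $\sum K_k\eta_k=0$. Replacing $K$ by $fK$ replaces $\eta_k$ by $\eta_k+e_k\log f$. Hence
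$$\kappa=1+\sum H_k\eta_k$$
does not depend on the choices of $H$ and $K$. It is a holomorphic function on $X$, so it is constant.

\textbf{Step I.} $\kappa$ is not a real number less than $2$.

Suppose it is. Regard $H$ and $K$ as vectors in $\C^3$. Their cross product is nowhere zero, has weight $-1$, and is independent of the choice of $H$. Put $\psi=\log|H\times K|^2+(2-\kappa)\psi_0$. Then condition (i) of Lemma \ref{Bott} holds, and $E\psi=1-\kappa$. The functions $\xi_k=e_k\psi-\eta_k$ are global and have weight one. They satisfy $\sum K_k\xi_k=\sum H_k\xi_k=0$, so they define a section of $\mathcal F^*$. This contradicts the lemma.

\textbf{Step II.} $\si(K)=0$ for both metrics.

Fix one of the metrics. Put $\mb h=\vartheta(H)$, $\mb k=\vartheta(K)$, $\mb r=\si(K)$, $\mb s=\si(H)$ and $L\mb v=\mb v+\mb s\times\mb v$. If the coefficients of a form $\xi$ have weight $w$, then \eqref{contr} gives $d\xi(H,K)=-(w+\kappa-1)\xi(K)$. So \eqref{cartan} yields
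\begin{equation}\label{sim}
\mb s\times\mb r=\kappa\mb r,\qquad L\mb k=\kappa\mb k+\mb r\times\mb h .
\end{equation}
Also $(e_k-\eta_k)\mb r=-\si(e_k)\times\mb r$. So the zero set of $\mb r$, which is algebraic, is invariant. If $\mb r\not\equiv0$, then $\mb r$ has no zeros by minimality.

In that case \eqref{sim} shows that $L$ has eigenvalues $1,1+\kappa,1-\kappa$. By Step I, $\kappa\notin\{0,\pm1,\frac12\}$, so $L$ and $L-\kappa$ are invertible. Put $\mb x=L^{-1}\mb h\neq0$. Then $L(\mb r\times\mb x)=\kappa\,\mb r\times\mb x+\mb r\times\mb h$, and comparison with \eqref{sim} gives $\mb k=\mb r\times\mb x$. Hence $\mb x$ does not change when $H$ is replaced by $H+fK$. So $\mb x$ is global and has weight $-1$, contrary to \eqref{neg}.

\textbf{Step III.} Conclusion.

Now $\mb s\times\mb k=(\kappa-1)\mb k$ with $\kappa\ne1$, so $\mb k\cdot\mb k=0$. Thus $\sum\a_iK_i^2=\sum\be_iK_i^2=0$, that is, $K_1^2=K_2^2=K_3^2$. We may therefore take $K$ to be a constant vector. Then $H\times K$ is global, which contradicts \eqref{neg}.
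\end{proof}

\subsection{The two types of invariant rays}

Let $q\ne0$ be a point of an invariant ray. At $q$ we have $e_k=\la_kE$ with $\la_k\in\C$. In this subsection all functions are evaluated at $q$. Thus \eqref{S1}--\eqref{S4} hold with $e_k$ replaced by multiplication by $\la_k$.

\begin{pro}\label{types}
After permuting the $e_k$ and changing their signs, one of the following holds.

Type I: $x_1\neq0$, and all $x_k,y_k,z_k$ other than $x_1,y_2$ vanish.

Type II: $x_k=-y_k=z_k=z\ne0$ for $k=1,2,3$, and $\la=0$.
\end{pro}

\begin{proof}
We begin with two observations.

(a) \textit{The $x_k,y_k$ do not all vanish.} Otherwise, adding the two equations \eqref{S4} gives $2\mu_1+\mu_2+\mu_3=0$ and its permutations. So all $\mu_k$, $w_k$ and $z_k$ vanish. By invariance all derivatives vanish too, and $q=0$.

(b) \textit{If $x_1=y_1=x_2=y_2=z_3=0$, the ray is of Type I.} Here $\g_1\mu_1=z_2^2/4$ and $\g_2\mu_2=z_1^2/4$. Equations \eqref{S4} for $y_1$ and $x_2$ give $\mu_2=-3\mu_1$ and $\mu_1=-3\mu_2$. So $z_1=z_2=0$. The equation for $x_1$ then gives $x_3y_3=0$, and only one of the nine functions is nonzero.

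Consider the matrix
$$M=\begin{pmatrix} z_1&\la_3-y_3&x_2-\la_2\\ x_3-\la_3&z_2&\la_1-y_1\\ \la_2-y_2&x_1-\la_1&z_3\end{pmatrix}.$$
The closedness of $d\phi_i$ says that its coefficient vector lies in $\ker M$. The bracket relations, applied to a function of weight one that is nonzero at $q$, give $M\la=0$. By (a), $M$ is singular. If $M=0$, then $z_k=0$ and $x_k=y_k=\la_k$. Then \eqref{S4} gives $\mu_k=0$, so $\la=0$, contrary to (a). Hence $M$ has rank one or two.

\textbf{Case I.} $M$ has rank two. Let $\xi$ span its kernel, and write $d\phi_i=c_i\xi$ and $\la=c\,\xi$. The $c_i$ have sum zero and are not all zero. We have $x_1=c_2\xi_1$ and $y_1=c_3\xi_1$, and $M\xi=0$ reads $z_3\xi_3=(c_1-c_2)\xi_1\xi_2$.

Suppose $\xi_1\xi_2\xi_3\ne0$. At least two of the $z_k$ are nonzero, say $z_1$ and $z_2$. The first equation in \eqref{S1} gives $c=-2c_1=-2c_2$. Hence $z_3=0$ and $u_1=0$. The second equation in \eqref{S1} now gives $c=2c_2$. So all $c_i$ vanish, a contradiction.

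Suppose $\xi_3=0$ and $\xi_1\xi_2\ne0$. Then $c_1=c_2\neq0$, $c_3=-2c_1$ and $z_1=z_2=x_3=y_3=0$. So all $u_k$ vanish, and \eqref{S2} gives $c=-3c_1$. The third equation in \eqref{S1} gives $z_3=0$. Then \eqref{S4} for $x_1$ gives $c=c_1$, a contradiction.

If $\xi_1=\xi_2=0$, then (b) applies.

\textbf{Case II.} $M$ has rank one. Write $M_{kl}=\nu_k\ze_l$. Then
$$z_1=\nu_1\ze_1,\qquad x_1=\la_1+\nu_3\ze_2,\qquad y_1=\la_1-\nu_2\ze_3 .$$
Since $\la$ and $d\phi_1$ annihilate $\ze$,
\begin{equation}\label{zeta}
\ze_1\big(3\la_1-2\nu_2\ze_3+2\nu_3\ze_2\big)=0 .
\end{equation}

Suppose $\ze_1=\ze_2=0$. Then $\la_3=x_3=y_3=z_1=z_2=0$, $x_1=\la_1$ and $y_2=\la_2$. Equation \eqref{S4} for $x_1$ gives $z_3=0$. Those for $x_3,y_3$ give $x_1y_1=x_2y_2=0$. Those for $y_1,x_2$ then give $y_1=x_2=0$. This is Type I.

Suppose $\ze_3=0$ and $\ze_1\ze_2\ne0$. Then $z_3=0$, so $u_1=u_2=0$. By \eqref{zeta},
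$$y_1=-2x_1=\la_1=-\tfrac23\nu_3\ze_2,\qquad x_2=-2y_2=\la_2=\tfrac23\nu_3\ze_1 .$$
If $\nu_3=0$, then (b) applies. Otherwise \eqref{S1} gives $z_2=0$ and $u_3=0$. Then \eqref{S2} becomes $\la_1\la_2=\frac32\la_1\la_2$, which is impossible.

Finally suppose $\ze_1\ze_2\ze_3\ne0$. Put $\nu_k=3m_k\ze_k$ and $q_k=\ze_k^2$. By \eqref{zeta},
$$z_1=3m_1q_1,\qquad (\la_1,x_1,y_1)=\ze_2\ze_3\,(2m_2-2m_3,\ 2m_2+m_3,\ -m_2-2m_3).$$
Equations \eqref{S1} and \eqref{S2} give three expressions for $u_3/(\ze_1\ze_2)$:
\begin{equation}\label{mq}
3m_1(m_1+2m_2)q_1=3m_2(2m_1+m_2)q_2=(5m_1m_2+m_1m_3+m_2m_3+2m_3^2)q_3 .
\end{equation}
By the first equality and its permutations, if one $m_k$ vanishes then all do. So none vanishes. Multiplying the three cyclic versions of the first equality gives $(m_1-m_2)(m_2-m_3)(m_3-m_1)=0$. After relabelling, and rescaling $\ze$, we may take $(m_1,m_2,m_3)=(1,1,m)$. Then \eqref{mq} and its permutations give
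$$q_1=q_2,\qquad 9q_1=(5+2m+2m^2)q_3,\qquad (1+2m)q_1=m(m+2)q_3 .$$
Hence $(m-1)^2(4m+5)=0$. Also $\la_3=0$, and \eqref{S4} for $y_3$ gives $\mu_1=0$. If $m=-\frac54$, then $q_3=\frac85q_1$ and $\g_1\mu_1=(\frac95+\frac94)q_1^2\ne0$. So $m=1$ and $q_1=q_2=q_3$. After sign changes this is Type II.
\end{proof}

\subsection{A valuation at an invariant ray}\label{local}

Fix an invariant ray. Put $\rho=x_1$ for Type I and $\rho=z_1$ for Type II, and choose $q$ on the ray with $\rho(q)=1$. The ring $\cR[1/\rho]$ is a Laurent polynomial ring in $\rho$ over its part of weight zero. Let $(\cO,\m)$ be the localization of that part at the ray. The derivations $\p_k=e_k/\rho$ act on $\cO$ and preserve $\m$.

For Type II we have, modulo combinations of the $\p_k$ with coefficients in $\m$,
\begin{equation}\label{brII}
[\p_1,\p_2]\equiv[\p_2,\p_3]\equiv[\p_3,\p_1]\equiv\p_1+\p_2+\p_3 .
\end{equation}

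For Type I put $b=y_2(q)$ and $\Lambda=\p_2-b\p_1$. Consider a stable ideal of $\cO$ containing $y_2/\rho-b$ and the ratios to $\rho$ of the seven functions that vanish by definition of Type I. By \eqref{S1} it contains the $u_k/\rho^2$. By \eqref{S2}--\eqref{S4}, modulo this ideal,
\begin{equation}\label{rho}
(\p_1\rho,\p_2\rho,\p_3\rho)/\rho\equiv(1,b,0).
\end{equation}
So every generator of $\cR$ is congruent to a constant times a power of $\rho$. Thus \textit{these eight elements generate $\m$ as a stable ideal}. From \eqref{br} and \eqref{rho} we get, in the same sense as \eqref{brII},
\begin{equation}\label{brI}
[\p_1,\Lambda]\equiv0,\qquad[\Lambda,\p_3]\equiv0,\qquad[\p_1,\p_3]\equiv-\p_3 .
\end{equation}

A valuation $v$ of $\cO$ extends to the homogeneous elements of $\cR$ by $v(\rho)=0$. We write $f\preceq h$, $f\prec h$, $f\asymp h$ for $v(f)\ge v(h)$, $v(f)>v(h)$, $v(f)=v(h)$, where $v(0)=\infty$.

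\begin{lem}\label{val}
Suppose $\dim\cO>0$. In each of the following situations there is a valuation $v\ge0$ of $\cO$, positive exactly on $\m$, with the stated property for all nonzero homogeneous $f\in\cR$.

(i) The ray is of Type I, $\Lambda$ is nilpotent on $\m/\m^2$, and the eigenvalues of $\p_1$ on $\m/\m^2$ have nonpositive real parts. Then
$$e_1f-n(f)x_1f\prec f,\qquad e_2f-n(f)y_2f\prec f,\qquad e_3f\prec f .$$
Here $n(f)\in\C$ depends only on $v(f)$ and the weight of $f$, we have $n(fh)=n(f)+n(h)$, and $\operatorname{Re}n(f)$ is at most the weight of $f$.

(ii) The ray is of Type II, and all constant combinations of the $\p_k$ are nilpotent on $\m/\m^2$. Then $e_kf\prec f$ for all $k$.
\end{lem}

\begin{proof}
The $\p_k$ lift to the normalized blow-up of $\m$ and are tangent to each component of the exceptional divisor. Let $v_1$ be the order of vanishing along one component. Then $v_1(\p_kf)\ge v_1(f)$. So the $\p_k$ act on the associated graded ring $G$, which is a domain, and \eqref{brI} or \eqref{brII} holds exactly on $G$. Each graded piece of $G$ is a subquotient of some $\cO/\m^j$. Hence the hypotheses on nilpotency and on eigenvalues carry over to these pieces.

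A valuation of $G$, applied to initial forms, refines $v_1$ lexicographically. We can then pass to the new graded domain and repeat. We use the following refinement. If $N$ is a locally nilpotent derivation of $G$ preserving the grading, then $f\mapsto-\max\{j:N^jf\ne0\}$ is a valuation. The derivation $N$ strictly increases it, and derivations commuting with $N$ do not decrease it.

In case (ii), refine first by the central element $\p_1+\p_2+\p_3$. On the new graded ring $\p_1$ and $\p_2$ commute, and we refine by each in turn. Since $\p_k\rho/\rho\in\m$, the claim follows.

In case (i), grade $G$ by the generalized eigenspaces of $\p_1$. Order $\C$ lexicographically by real and imaginary parts, and refine by minus the largest eigenvalue $\nu$ occurring in an element. By \eqref{brI}, $\p_3$ lowers eigenvalues by one, so it strictly increases the refined valuation. Now refine by the nilpotent part of $\p_1$ and then by $\Lambda$, which commutes with it. For nonzero $f\in\cO$ we obtain $\p_1f-\nu f\prec f$, $\Lambda f\prec f$ and $\p_3f\prec f$. Here $-\nu$ is a component of $v(f)$, and $\operatorname{Re}\nu\le0$. By \eqref{rho}, the claim holds with $n(\rho^wf)=w+\nu$.
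\end{proof}

\subsection{Exclusion of Type II}

\begin{pro}\label{noII}
$Y$ contains no invariant ray of Type II.
\end{pro}

\begin{proof}
Suppose it does. Put $z=z_1$, and introduce the following elements, which vanish on the ray:
$$\De_1=z_2-z_3,\qquad A_1=x_1-z_2,\qquad B_1=y_1+z_3,\qquad U_1=u_1-z_2z_3 .$$
They are not all zero in $\cR$. Otherwise $x_1=x_2=x_3\not\equiv0$ on $\Omega$. This is impossible, because $x_k^2/\a_k\ge0$ and the $\a_k$ do not have the same sign. In particular $\dim\cO>0$.

Equations \eqref{S1} become
\begin{equation}\label{H0}
\begin{gathered}
e_1z_1=2z_1(\De_1+A_1+B_1),\\
e_1z_2=2z_2(\De_1+A_1)-2U_1,\qquad e_1z_3=2z_3(\De_1+B_1)+2U_1 .
\end{gathered}
\end{equation}
Let $\equiv$ denote congruence modulo the products of one of the $A_k,B_k,U_k$ with one of the $\De_l,A_l,B_l,U_l$. Substitution in \eqref{defs}, \eqref{S4}, \eqref{S2} and \eqref{S3} gives
\begin{gather}
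\g_1\mu_1\equiv z(B_1-A_1)+\tfrac14\De_1^2,\label{H1}\\
e_1A_1\equiv2U_1-\g_1\mu_3-\tfrac34\De_1^2,\qquad e_1B_1\equiv2U_1-\g_1\mu_2-\tfrac34\De_1^2,\label{H2}\\
\begin{aligned}
e_1A_2&\equiv U_3-2U_1+z(B_2-A_2-B_3)-\De_1\De_2,\\
e_2B_1&\equiv U_3-2U_2+z(B_1-A_1+A_3)-\De_1\De_2,\\
e_1B_2+e_2A_1&\equiv-U_3+z(A_1-B_2)-\De_1\De_2 .
\end{aligned}\label{H3}
\end{gather}

\textbf{Step I.} The hypothesis of Lemma \ref{val}(ii) holds.

The $e_k$ vanish at $q$. They act on the Zariski cotangent space of $Y$ at $q$, which contains $\m/\m^2$, through the nilpotent Lie algebra \eqref{brII}. If the claim fails, there is a nonzero tangent vector $f\mapsto\dot f$ at $q$ with $(e_kf)^{\textstyle\cdot}=\theta_k\dot f$ for all $f$, where $\theta\ne0$ and $\sum\theta_k=0$. It is determined by its values on $z_k,A_k,B_k$. From \eqref{H0}, and from the sum of the equations \eqref{H3}, we get
\begin{gather}
\theta_1(\dot z_2+\dot z_3-\dot z_1)=2\dot\De_1,\qquad
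\dot A_1=\dot U_1-\tfrac12\theta_1\dot\De_2,\qquad
\dot B_1=-\dot U_1+\tfrac12\theta_1\dot\De_3,\label{L1}\\
\theta_1(\dot A_2+\dot B_2)+\theta_2(\dot A_1+\dot B_1)=\dot U_3-2\dot U_1-2\dot U_2+\dot B_1-\dot A_2+\dot A_3-\dot B_3 .\label{L2}
\end{gather}
If all $\dot z_k$ vanish, then $\dot A_k=\dot U_k=-\dot B_k$. Then \eqref{L2} gives $\dot U_3=\dot U_1+\dot U_2$ and its permutations, so the tangent vector is zero.

Hence the three cyclic versions of the first equation in \eqref{L1} have a nonzero solution $(\dot z_k)$. Their determinant is $4\theta_1\theta_2\theta_3$. So we may assume $\theta=(t,-t,0)$ with $t\ne0$, and then, after scaling, $(\dot z_k)=(t+2,t+2,2)$. Now \eqref{L1} gives
$$\dot A_1=\dot U_1+\tfrac12t^2,\quad \dot B_1=-\dot U_1,\quad \dot A_2=\dot U_2,\quad \dot B_2=-\dot U_2-\tfrac12t^2,\quad \dot A_3=-\dot B_3=\dot U_3 .$$
The three versions of \eqref{L2} give $\dot U_3=0$ and $\dot U_1=\dot U_2=t^3/6$. By \eqref{H2} for $A_3$ and $B_3$, we have $\dot\mu_1=\dot\mu_2=0$. Then \eqref{H1} gives $\dot A_1=\dot B_1$, so $t=-\frac32$. But \eqref{H2} gives $t\dot B_1=2\dot U_1$, so $t=-2$. This contradiction proves the claim.

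\textbf{Step II.} The second order terms.

Take the valuation of Lemma \ref{val}(ii). Let $\ep\ne0$ be an element of least value among the $A_k,B_k,U_k,\De_k^2$, and write $f\approx h$ if $f-h\prec\ep$. Then \eqref{H1}--\eqref{H3} hold with $\approx$, and the left sides of \eqref{H2} and \eqref{H3} are $\approx0$. By \eqref{H2}, $\mu_1\approx\mu_2\approx\mu_3$. Put $\pi_k=\g_k\mu_1-\frac14\De_k^2$. Then
\begin{equation}\label{pi}
\begin{gathered}
z(B_k-A_k)\approx\pi_k,\qquad 2U_k\approx\pi_k+\De_k^2,\\
z(A_3+B_3)\approx2(\pi_2-\pi_1)+\De_2^2-\De_1^2 .
\end{gathered}
\end{equation}
The last relation is the difference of the first two equations in \eqref{H3}. Insert \eqref{pi} into the third equation in \eqref{H3}. Since $\sum\De_k=0$, the terms in $\De$ cancel, and what remains is $\pi_3\approx\pi_1+\pi_2$. With its permutations, this gives $\pi_k\approx0$, that is, $\De_k^2\approx4\g_k\mu_1$.

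Now $\sum\De_k=0$ implies $(\De_3^2-\De_1^2-\De_2^2)^2-4\De_1^2\De_2^2=0$. Comparison with \eqref{heron} gives $\mu_1\prec\ep$, and hence $\De_k^2\prec\ep$. By \eqref{pi}, also $A_k,B_k,U_k\prec\ep$. This contradicts the choice of $\ep$.
\end{proof}

\section{The characterization of Family 5}\label{s4}

By Propositions \ref{ray}, \ref{types} and \ref{noII}, the cone $Y$ contains an invariant ray of Type I. We fix one and keep the notation of \S\ref{local}. In particular $\rho=x_1$.

\subsection{The exponents at a ray of Type I}

\begin{pro}\label{exp}
$\Lambda$ is nilpotent on $\m/\m^2$, and the eigenvalues of $\p_1$ on $\m/\m^2$ have nonpositive real parts.
\end{pro}

\begin{proof}
The two operators commute on $\m/\m^2$. So it suffices to show that, for every $c\in\C$, the derivation $D=\p_1+c\Lambda$ has no eigenvalue with positive real part there. Suppose it has one. We shall construct a nontrivial formal solution with a translational symmetry, and then show that no such solution exists.

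\textbf{Step I.} Restriction to the positive exponents.

The completion $\hO$ is reduced, since $\cO$ is a local ring of a variety. Let $\cA$ be the free $\hO$-module on the $\p_k$. The Jordan decompositions of $D$ on the spaces $\cO/\m^j$, and of $[D,\cdot\,]$ on the spaces $\cA/\m^j\cA$, pass to the limit. Call an element \textit{pure of degree $\nu$} if the semisimple part multiplies it by $\nu$. Degrees add under products, under brackets, and under the action of $\cA$ on $\hO$.

Choose pure generators $t_j$ of $\m\hO$, of degrees $\nu_j$, that lift a basis of $\m/\m^2$. By \eqref{brI}, $\cA$ has a pure basis $Z_1,Z_2,Z$ of degrees $0,0,-1$, with $Z\equiv\p_3$ modulo $\m\cA$. Let $I$ be the ideal generated by the $t_j$ with $\operatorname{Re}\nu_j\le0$. It contains every pure element of $\m\hO$ whose degree has nonpositive real part. Hence $I$ is stable.

We claim that $\dim\hO/I>0$. Otherwise finitely many monomials generate $\hO$ as a module over the power series in the $t_j$ with $\operatorname{Re}\nu_j\le0$. The real parts of all degrees are then bounded above. So a generator $t_j$ with $\operatorname{Re}\nu_j>0$ is nilpotent, which is impossible.

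\textbf{Step II.} Construction of a symmetry.

The ring $\hO/I$ is the completion of the graded algebra $G$ generated by the $t_j$ with $\operatorname{Re}\nu_j>0$. The derivation $Z$ acts on $G$ with degree $-1$, so it is locally nilpotent. We show that it has a zero on $\Spec G$ other than the origin. This is a case of the principle that additive group actions on affine varieties have no isolated fixed points \cite{bb}, and we give a direct proof.

Take a point $p\ne0$ of $\Spec G$. Let $m_j$ be the degree of the polynomial $s\mapsto t_j(\exp(sZ)p)$, ignoring those $j$ for which it is zero. Then $Z^{m_j}t_j$ is a nonzero element of the maximal ideal, of degree $\nu_j-m_j$. Hence $r=\max_j m_j/\operatorname{Re}\nu_j<1$. For $s>0$ let $p_s\in\Spec G$ be the point with coordinates $s^{-r\nu_j}t_j(\exp(sZ)p)$. As $s\to\infty$, the points $p_s$ stay bounded and stay away from $0$, and $(Zt_j)(p_s)=O(s^{r-1})$. Any limit point is a zero of $Z$ other than the origin.

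The zero set of $Z$ is invariant under the scalings $t_j\mapsto s^{\nu_j}t_j$, so the origin is not isolated in it. Let $J$ be the ideal generated by $I$ and $Z(\hO)$. We have shown that $\dim\hO/J>0$. The brackets $[Z_i,Z]$ have degree $-1$, so their coefficients along $Z_1,Z_2$ lie in $I$. It follows that $[\p_k,Z]\in\hO Z+J\cA$, and that $J$ is stable.

Let $\cB$ be the quotient of $\hO$ by a minimal prime over $J$. It is a complete local domain of positive dimension. \textit{For the rest of this proof we work in $\cB[\rho^{\pm1}]$, and $\m$ denotes the maximal ideal of $\cB$.} All eigenvalues of $D$ on $\m^j/\m^{j+1}$, for $j\ge1$, have positive real parts. Taking initial forms and using \eqref{rho}, we obtain the following principle.

\begin{quote}
$(*)$ Let $f\in\m$, or $f\in\rho\cB$. If $e_1f$ and $e_2f$ lie in $\rho\m f$, then $f=0$.
\end{quote}

The derivation $Z$ annihilates $\cB$, and $[D,Z]=\kappa Z$ with $\kappa\equiv-1$ modulo $\m$. So $h=Z\rho/\rho$ satisfies $Dh=\kappa h$, and taking initial forms gives $h=0$. Thus $T=\rho Z=\sum T_ie_i$ acts as the zero derivation, and
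$$(T_1,T_2,T_3)\equiv(0,0,1)\bmod\m,\qquad [e_k,T]=\eta_kT,\quad \eta_k\in\rho\m .$$
By \eqref{contr} and $(*)$,
\begin{equation}\label{phiT}
d\phi_i(T)=0,\qquad i=1,2,3.
\end{equation}

\textbf{Step III.} $\Lambda$ is nilpotent on the cotangent space $\m/\m^2$ of $\cB$.

Since $Z$ acts as zero, $\p_3$ acts as zero on $\m/\m^2$. Suppose that $\p_1,\p_2$ have a common eigenvector in the dual space on which $\Lambda$ is nonzero. For $f\in\rho^w\m$, let $\dot f$ be its value on $f/\rho^w$. For $f\in\rho\m$ we have $(e_kf)^{\textstyle\cdot}=p_k\dot f$, with constants satisfying $p_3=0$ and $p_2\ne bp_1$.

The equations for $e_3z_1$, $e_3y_3$ and $e_2y_1$ give, in this order, $\dot u_3=\dot y_1=\dot x_2=0$. By \eqref{S1},
$$p_1(\dot w_3+\dot z_3)=2\dot w_3,\qquad p_2(\dot w_3+\dot z_3)=2b\dot w_3 .$$
So $\dot w_3=\dot z_3=0$, and then $\dot u_1=\dot u_2=0$. Now $(p_1-2)\dot z_1=(p_2-2b)\dot z_1=0$, so $\dot z_1=\dot z_2=0$. By \eqref{S3} and \eqref{S2},
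$$p_1\dot x_3=\dot x_3-\dot y_3,\qquad p_2\dot x_3=b(\dot x_3-\dot y_3).$$
So $\dot x_3=\dot y_3=0$. Finally, with $P,Q$ as in \eqref{C2},
$$(y_2e_1-x_1e_2)\frac{y_2}{x_1}=\frac{y_2}{x_1}(N_3-u_3)-Q-\frac{y_2^2}{x_1^2}P .$$
The eigenvector annihilates the right side. Hence it annihilates $\Lambda(y_2/x_1)$, and therefore $y_2/x_1-b$. Its kernel is thus a stable ideal containing the eight generators of \S\ref{local}. So the eigenvector is zero, a contradiction.

\textbf{Step IV.} $\tau_i(T)=0$ for both metrics.

Put $r_i=\tau_i(T)\in\rho\m$. By \eqref{flat} and \eqref{contr},
$$\a_1(e_k-\eta_k)r_1=\tau_3(e_k)r_2-\tau_2(e_k)r_3 .$$
Modulo $\rho\m$ we have $\tau_1\equiv\tau_2\equiv0$ and $\tau_3\equiv\rho(\a_1b\,\om^1-\a_2\om^2)$. Suppose that the $r_i$ are not all zero. Let $j\ge1$ be the least $\m$-adic order of the $r_i/\rho$, and let $\bar r_i$ be their classes in $\m^j/\m^{j+1}$.

Then $(D+1)\bar r_3=0$, so $\bar r_3=0$. One of the two classes $a_1\bar r_1\pm ia_2\bar r_2$ is therefore nonzero. It is a common eigenvector of $\p_1+1$ and $\p_2+b$, with eigenvalues
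$$p_1=\mp i\,b\,a_1/a_2,\qquad p_2=\pm i\,a_2/a_1 .$$
Thus $p_2\ne0$ and $p_1p_2=b$. By Step III, $p_2=bp_1$. Hence $b\neq0$ and $p_1^2=1$. But $p_1-1$ is an eigenvalue of $D$ on $\m^j/\m^{j+1}$, so it has positive real part. This is a contradiction. The argument for $g_\be$ is the same.

\textbf{Step V.} The contradiction.

By Step IV and \eqref{tau}, used for both $\a$ and $\be$,
\begin{equation}\label{T1}
2x_1T_2=w_1T_3,\qquad 2y_1T_3=-w_1T_2 .
\end{equation}
By \eqref{phiT} and \eqref{T1}, the components of $[e_1,T]=\eta_1T$ are
\begin{equation}\label{T2}
\begin{aligned}
(e_1-\eta_1)T_1&=y_2T_2+x_3T_3=s_1T_1,\\
(e_1-\eta_1)T_2&=z_2T_3-x_1T_2=\tfrac12(z_2-z_3)T_3,\\
(e_1-\eta_1)T_3&=-z_3T_2-y_1T_3=\tfrac12(z_2-z_3)T_2 .
\end{aligned}
\end{equation}
Multiplying the first line by $2T_1$ and using the permutations of \eqref{T1}, we get
\begin{equation}\label{T3}
2s_1T_1^2=(z_2-z_3)T_2T_3 .
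\end{equation}
These formulas hold cyclically. They show that $(e_k-2\eta_k)T_i^2$ does not depend on $i$. By $(*)$, $T_1^2=T_2^2$.

Suppose $T_1=T_2=0$. Then \eqref{T1} gives $w_1=w_2=y_1=x_2=0$, \eqref{T2} gives $z_2=z_3$, and \eqref{phiT} gives $x_3=y_3=0$. So Lemma \ref{planar} applies, and $(*)$ gives $y_2/x_1=b$. All eight generators of $\m$ vanish, contrary to $\dim\cB>0$.

Hence $t=T_2/T_3$ is a nonzero element of $\m$. By \eqref{T1}, $2s_3T_1T_2=w_3(T_2^2-T_1^2)=0$. So $s_3=0$, and $z_1=z_2$ by \eqref{T3}. Equations \eqref{T1} and \eqref{T3} give
$$w_1=2tx_1,\qquad y_1=-t^2x_1,\qquad z_1=z_2=t(2-t^2)x_1,\qquad z_3=t^3x_1 .$$
By \eqref{T2}, $e_1t=t(1-t^2)^2x_1$. By \eqref{S1},
$$\frac{e_1z_1}{z_1}=2(1-t^2)x_1,\qquad \frac{e_1w_1}{w_1}=(2-t^2-t^4)x_1 .$$
The logarithmic derivative of $2z_1/w_1=2-t^2$ along $e_1$ therefore gives
$$-t^2(1-t^2)=-\frac{2t^2(1-t^2)^2}{2-t^2}.$$
This forces $t=0$, a contradiction.
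\end{proof}

\subsection{Vanishing of the remaining coefficients}

\begin{pro}\label{vanish}
In $\cR$ we have $z_1=z_2=z_3=y_1=x_2=0$ and $x_3=y_3$.
\end{pro}

\begin{proof}
If $\dim\cO=0$, then $Y$ is the ray and there is nothing to prove. Otherwise Proposition \ref{exp} allows us to use the valuation of Lemma \ref{val}(i). We have $x_1\asymp1$, while $y_1,x_2,x_3,y_3,z_k\prec1$. Since $\operatorname{Re}n(f)$ is at most the weight of $f$,
\begin{equation}\label{key}
(e_1-jx_1)f\asymp f\qquad\text{whenever the integer $j$ exceeds the weight of $f$.}
\end{equation}
Applied to $e_1z_1=2s_1z_1$, this gives
$$z_1=0,\qquad\text{and hence}\qquad u_2=u_3=0 .$$
Put $\de=x_3-y_3$, and recall that $V_2=e_3y_1-x_3y_1$. By \eqref{S2} and \eqref{S3},
\begin{gather}
e_1y_3=z_2x_2-x_1\de,\qquad e_2x_3=u_1+y_2\de,\qquad e_3y_2=u_1-x_3(x_2-y_2),\label{D0}\\
(e_1-2x_1)\de=s_3y_1-V_2-z_2x_2,\label{D1}\\
(e_2-2y_2)\de=e_3x_2-(x_3+2y_3)x_2+2u_1 .\label{D2}
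\end{gather}
It suffices to show that $z_2=z_3=y_1=x_2=0$, for then $\de=0$ by \eqref{D1} and \eqref{key}.

If $b\ne0$, then $e_2z_2=2s_2z_2$ forces $z_2=0$, since otherwise $n(z_2)=2$. So $u_1=0$ as well. It remains to exclude Cases I and II below and to treat Case III.

\textbf{Case I.} $b\ne0$ and $z_3\ne0$. By \eqref{C1}, $s_3=0$. Then \eqref{D0} gives $e_1y_3=2x_1y_3$, so $x_3=y_3=0$. Equations \eqref{S4} for $x_3,y_3$ give $\mu_1=\mu_2=0$. Write $x=x_1$, $y=y_2$ and $m=-z_3^2/4\ne0$. Then $y_1=m/x$ and $x_2=m/y$. Equations \eqref{S1}, \eqref{S2} and \eqref{S4} give $e_1m=4m^2/x$, $e_2m=4m^2/y$ and
$$e_1x=x^2+3m,\qquad e_1y=(y^3+3my)/x,\qquad e_2x=(x^3+3mx)/y .$$
Now \eqref{S3} becomes
$$\big(m+(x-y)^2\big)\big(m+(x+y)^2\big)=0 .$$
After changing the sign of $e_2$ if necessary, $m=-(x-y)^2$. The logarithmic derivative of this identity along $e_1$ gives $2m=x^2+xy+y^2+3m$. Hence $3xy=0$, which contradicts $m\ne0$.

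\textbf{Case II.} $b\ne0$, $z_3=0$, and $y_1,x_2$ are not both zero. Since all $z_k$ and $u_k$ vanish, we may replace $e_k$ by $e_k/\sqrt{\g_k}$. This preserves the equations and the conclusion of Lemma \ref{val}(i), and makes all $\g_k$ equal to $1$. The elements $f_\pm=x_2\pm y_1$ then satisfy
$$e_1f_\pm=(y_1\mp y_2)f_\pm,\qquad e_2f_\pm=(x_2\mp x_1)f_\pm .$$
One of them is nonzero, so Lemma \ref{val}(i) gives $x_1^2-y_2^2\prec1$. After changing the sign of $e_2$ if necessary, $h=x_1-y_2\prec1$. Then $n(f_\pm)=\mp1$ whenever $f_\pm\ne0$. By \eqref{D1}, \eqref{D2} and \eqref{S4},
\begin{gather}
(e_1+e_2-2x_1-2y_2-y_1)\de=(e_3-x_3-2y_3)f_-,\label{E1}\\
(e_3-s_3)\de=hy_1-y_2f_- .\label{E2}
\end{gather}
The left side of \eqref{E1} is $\asymp\de$.

Suppose $f_-\ne0$. Then $\de\prec f_-$ by \eqref{E1}, and $hy_1\asymp f_-$ by \eqref{E2}. So $f_-\prec y_1$ and $y_1\asymp f_+$. Hence $n(h)=n(f_-)-n(f_+)=2$. This is impossible, because $h$ has weight one.

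Therefore $f_-=0$. Then $\de=0$ by \eqref{E1}, and $h=0$ by \eqref{E2}. Write $x=x_1=y_2$ and $y=y_1=x_2\ne0$. We have
$$e_1x=e_2x=x^2-\mu_3,\qquad e_1y=y(y-x),\qquad e_1\mu_3=0 .$$
Equation \eqref{S3} reads $2xy-y^2=-2\mu_3$. Applying $e_1$ gives $0=2y(2xy-y^2-\mu_3)=-6y\mu_3$. So $\mu_3=0$ and $y=2x$, contrary to $y\prec x$.

\textbf{Case III.} $b=0$. Now $y_2\prec1$, and $e_2f\prec f$, $e_3f\prec f$ for all nonzero homogeneous $f$. Let $\ep$ be an element of least value among $x_3,y_3,z_3$. By \eqref{S1} and \eqref{key},
$$z_2\asymp u_1\preceq z_3\preceq\ep .$$
Consider the equations
$$e_2y_1=z_3x_3-x_2(x_1-y_1),\qquad e_2x_2=x_2^2-\frac{\g_2}{\g_1}\Big(x_1y_1+\frac{w_1^2}4\Big)+\frac{z_3^2}4 .$$
Let $f$ be an element of least value among $y_1,x_2$. If $\ep^2\prec f$, the two equations give $x_2\prec f$ and $y_1\prec f$, which is absurd. Hence
\begin{equation}\label{F1}
y_1,x_2\preceq\ep^2 .
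\end{equation}
If $\ep=0$ we are done. Suppose $\ep\ne0$. Then $V_2\prec\ep^2$, and $\de\prec\ep^2$ by \eqref{D1}.

If $z_2\ne0$, then $z_3\ne0$, and \eqref{S1} gives $e_2\log(z_2/z_3)=2y_2$ and $e_3\log(z_2/z_3)=-2x_3$. The bracket relation for $[e_2,e_3]$ then gives $e_2x_3+e_3y_2=x_2x_3+y_2y_3$. By \eqref{D0} we conclude that
\begin{equation}\label{F2}
\text{either}\quad z_2=u_1=0\qquad\text{or}\qquad z_2\asymp u_1=x_2x_3-y_2\de .
\end{equation}
In both cases $z_2,u_1\prec\ep^2$. It follows that $e_1y_3\prec\ep$ and $e_1z_3\prec\ep$. One of $y_3,z_3$ is $\asymp\ep$, so $n(\ep)=0$.

Next we use \eqref{C2}. By \eqref{S4}, \eqref{S2} and \eqref{F1},
$$P,Q\preceq\ep^2,\qquad V_3+W_3=N_3\preceq\ep^2,\qquad e_3x_1\preceq\ep,\qquad e_3y_2\prec\ep .$$
The first equation in \eqref{C2} gives $(e_1-4x_1)W_3\preceq\ep^2$. So $V_3,W_3\preceq\ep^2$ by \eqref{key}. The second equation then gives $(e_1-2x_1)Q\prec\ep^2$. If $Q\asymp\ep^2$, then $n(Q)=0$ and $(e_1-2x_1)Q\asymp\ep^2$. Therefore
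$$-Q=\frac{\g_2}{\g_3}\Big(x_3y_3+\frac{z_2^2}{4}\Big)+\frac34z_3^2\prec\ep^2 .$$
Since $\de,z_2\prec\ep$, this implies
\begin{equation}\label{F3}
x_3\asymp y_3\asymp s_3\asymp z_3\asymp\ep .
\end{equation}

Finally, two of the cyclic versions of \eqref{C1} read
$$z_3V_2=x_3u_1+z_2(w_1x_2+z_2y_2),\qquad z_3^2s_3=-z_2W_3-y_2u_1-z_2z_3y_3 .$$
The first gives $V_2\preceq z_2$. If $\ep^3\prec z_2$, then \eqref{D1} gives $\de\preceq z_2$, and \eqref{F2} gives $z_2\prec z_2$. So $u_1\asymp z_2\preceq\ep^3$. The second identity now gives $z_3^2s_3\prec\ep^3$, contrary to \eqref{F3}. Hence $\ep=0$, and the proof is complete.
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorems \ref{main} and \ref{main2}]
By Lemma \ref{fg}, $\chi$ is analytic. If $\cR=\C$ for some ball $\Omega$, then $\chi$ is affine on $\chi^{-1}(\Omega)$ by Lemma \ref{integrate}, and hence everywhere.

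Otherwise, for every ball $\Omega$, the cone $Y$ contains an invariant ray of Type I by Propositions \ref{ray}, \ref{types} and \ref{noII}. Proposition \ref{vanish} shows that the hypotheses of Lemma \ref{planar} hold in $\cR$. Homogeneous identities in $\cR$ are identities between functions on $\Omega$. So Lemma \ref{integrate} applies, and $\chi$ belongs to Family 5 near every point. This proves Theorem \ref{main}.

Theorem \ref{main2} follows by applying Theorem \ref{main} to the second alternative in Proposition \ref{known}.
\end{proof}

The proof used universality only through the fact that $\dv\mb B$ and $\dv\mb B^{-1}$ are local gradients. Two materials are enough to ensure this, so we also have the following statement.

\begin{cor}
Let $\chi$ have three distinct constant principal stretches. Suppose that $\chi$ is in equilibrium for two Mooney--Rivlin energies $c_1I_1+c_2I_2$ that are not proportional. Then $\chi$ is affine or belongs locally to Family 5.
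\end{cor}

\end{document}
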